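\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\imb}{imb}
\DeclareMathOperator{\dist}{dist}

\title[Topological mixing of typical interval exchanges]{Topological mixing of typical interval exchanges and translation flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
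We prove that Lebesgue almost every interval exchange transformation of genus at least two is topologically mixing, and that so is the vertical flow of almost every translation surface of genus at least two.
By desubstitution, a failure of mixing is turned into a balance property that typical interval exchanges do not have.
\end{abstract}
\maketitle

\section{Introduction}
Interval exchange transformations generalize rotations of the circle: an interval is cut into finitely many pieces, which are put back in another order.
They arise as first return maps of straight-line flows on translation surfaces, and the genus of the surface can be read from the permutation.
Their natural codings are words of linear factor complexity.
Rauzy-Veech induction~\cite{Rau79,Vee82} writes these words as infinite compositions of substitutions, and we work with this $S$-adic description throughout.

For almost every choice of the lengths, an interval exchange with irreducible permutation is minimal~\cite{Kea75} and uniquely ergodic~\cite{Mas82,Vee82}.
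It is never mixing in the measure-theoretic sense~\cite{Kat80}.
Unless the permutation is a rotation, it is almost surely topologically weakly mixing~\cite{NR97}, and even weakly mixing by the theorem of Avila and Forni~\cite{AF07}.
Thus, for two intervals $U$ and~$V$, the times~$n$ with $T^nU \cap V = \emptyset$ have density zero.
In genus at least two, Avila, Forni and Safaee~\cite{AFS23} made weak mixing quantitative with a polynomial rate.

Topological mixing asks that there be only finitely many such times.
No exchange of three intervals has this property~\cite{BC13}.
Answering a question of Boshernitzan, Chaika~\cite{Cha09} constructed an exchange of four intervals that has it.
Chaika and Fickenscher~\cite{CF15} then proved that it holds on a residual set in each non-degenerate Rauzy class on more than three letters, and obtained some topologically mixing billiard flows.
These constructions need extremely good periodic approximations, so they give no information on Lebesgue typical parameters.
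As far as we know, topological mixing had not been established on any set of positive measure.

Here we settle the question for Lebesgue measure.
Almost every interval exchange with a given irreducible permutation is topologically mixing if the genus is at least two (Theorem~\ref{t:iet}), and none is if the genus is one (Proposition~\ref{p:one}).
Almost every translation flow of genus at least two is also topologically mixing (Theorem~\ref{t:flow} and Corollary~\ref{c:surf}).

The focus on balance comes from the study of Arnoux-Rauzy words by Berth\'e, Cassaigne and Steiner~\cite{BCS13}.
They compare factors of equal length by desubstituting them and following their Parikh vectors from level to level, and they find finite blocks of the directive sequence that decide a balance question whatever comes afterwards.
We proceed as follows.
A time~$t$ at which the image of~$U$ misses~$V$ is a constraint on all orbit segments of length~$t$.
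At a suitable level, followed by a suitable block, the constraint becomes a balance property: the numbers of certain markers in any two segments of length~$t$ differ by at most~$2$.
This is impossible for large~$t$, because typical interval exchanges are imbalanced at every large length.

Several other ingredients have a history.
The use of long powers of two words is taken from~\cite{Cha09,CF15}.
There the exponents are of the order of the product of the lengths of the two words, and our main task is to show that bounded exponents suffice.
A link between imbalance and topological mixing was found for two-letter substitutions by Kenyon, Sadun and Solomyak~\cite{KSS05}.
Our imbalances come from the deviations of ergodic sums described by Zorich~\cite{Zor97} and Forni~\cite{For02}.
The treatment of resonances builds on Veech's criterion~\cite{Vee84}, on the exclusion of parameters in~\cite{AF07,AFS23}, and on the twisted ergodic integrals of~\cite{BS18}.

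Section~\ref{sec:def} contains the definitions and the known facts that we use, and Section~\ref{sec:res} the statements.
The proofs occupy Section~\ref{sec:proofs}.
After some preparation on matrices in Section~\ref{s:mat}, we create imbalances in Section~\ref{s:imb} and balances in Section~\ref{s:bal}.
The level at which the two conflict is found in Sections~\ref{s:res} and~\ref{s:mix}.

\section{Definitions}\label{sec:def}

Our alphabet is $\mathcal{A} = \{1,\ldots,d\}$, with $d \ge 2$.
The \emph{Parikh vector} $[w] \in \Z^d$ of a word~$w$ counts the occurrences of each letter in~$w$.
We write $\|\cdot\|$ for the $\ell^1$-norm and its operator norm, $(\mathbf{e}_\alpha)$ for the canonical basis, $\one = (1,\ldots,1)$, and $e(x) = e^{2\pi i x}$.
A \emph{plane} is a linear subspace of dimension~$2$.
A subspace is \emph{rational} if it is spanned by rational vectors.

\begin{definition}[Interval exchanges]
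A \emph{permutation} is a pair $\pi = (\pi_t,\pi_b)$ of bijections from $\mathcal{A}$ to $\{1,\ldots,d\}$.
It is always assumed to be irreducible, that is, $\pi_t^{-1}\{1,\ldots,k\} \ne \pi_b^{-1}\{1,\ldots,k\}$ for $1 \le k < d$.
For $\lambda \in \R^d_{>0}$, cut $[0,\|\lambda\|)$ into left-closed, right-open intervals~$I_\alpha$ of lengths~$\lambda_\alpha$, in the order~$\pi_t$.
The \emph{interval exchange}~$T_\lambda$ translates them into the order~$\pi_b$.
Thus
$$
T_\lambda x = x + (\Omega\lambda)_\alpha \quad \mbox{for}\ x \in I_\alpha,
$$
where $\Omega = \Omega_\pi$ is the antisymmetric matrix with $\Omega_{\alpha\beta} = 1$ if $\pi_t(\alpha) < \pi_t(\beta)$ and $\pi_b(\alpha) > \pi_b(\beta)$, and $\Omega_{\alpha\beta} = 0$ if the two orders agree on $\{\alpha,\beta\}$.
The space $H = \Omega\R^d$ has even dimension~$2g$, and $g$ is the \emph{genus} of~$\pi$.
\end{definition}

For instance, the permutation that reverses $d$ letters has genus $\lfloor d/2 \rfloor$.
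Let $\Delta$ be the simplex of positive vectors of norm~$1$.
The words `almost every', the probability~$\PP$ and the expectation~$\EE$ refer to normalized Lebesgue measure on~$\Delta$.

\begin{definition}[Special flows, topological mixing]
For $h \in \R^d_{>0}$, the \emph{special flow} $(\varphi_t)$ over~$T_\lambda$ with roof~$h$ acts on $X = \bigcup_\alpha I_\alpha \times [0,h_\alpha)$.
Points move upwards at unit speed, and $(x,h_\alpha)$ is identified with $(T_\lambda x,0)$ for $x \in I_\alpha$.
The flow is \emph{topologically mixing} if, for all non-empty rectangles $U, V \subset X$ of the form $[x,x') \times [s,s')$, we have $\varphi_t U \cap V \ne \emptyset$ for all large real~$t$.
The map~$T_\lambda$ is \emph{topologically mixing} if, for all non-empty open sets $U, V$, we have $T_\lambda^n U \cap V \ne \emptyset$ for all large~$n$.
\end{definition}

\begin{remark}\label{r:meas}
The set $\varphi_t U \cap V$ is a finite union of rectangles, so it is non-empty exactly when its area is positive.
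This area is continuous in~$t$ and Borel in $(\lambda,h)$.
Hence the sets of parameters considered below are Borel, and the convention adopted for singular orbits plays no role.
\end{remark}

We recall Rauzy-Veech induction; see~\cite{Via06} for details.
It assigns to almost every~$\lambda$ an infinite path, starting at~$\pi$, in a finite strongly connected graph of permutations.
Each vertex has one outgoing and one incoming arrow of each of two types, top and bottom.
A finite path~$\gamma$ from $\pi$ to~$\pi'$ carries a substitution~$\sigma_\gamma$ and a matrix $B_\gamma \in \mathrm{SL}_d(\Z)$ whose rows are the vectors $[\sigma_\gamma(\alpha)]$.
One has
\begin{equation}\label{e:sympl}
\sigma_{\gamma\gamma'} = \sigma_\gamma \sigma_{\gamma'}, \qquad B_{\gamma\gamma'} = B_{\gamma'} B_\gamma, \qquad \Omega_\pi B_\gamma^T = B_\gamma^{-1} \Omega_{\pi'}.
\end{equation}
The path of~$\lambda$ starts with~$\gamma$ if and only if $\lambda = B_\gamma^T \lambda'$ with $\lambda'$ positive.
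In that case, every orbit of~$T_\lambda$ meets $[0,\|\lambda'\|)$, and the first return map is the exchange with data $(\pi',\lambda')$.
The points of its interval~$\alpha$ have itinerary $\sigma_\gamma(\alpha)$ until they return.

We fix a loop~$\gamma_*$ at~$\pi$ that is strongly positive and neat in the sense of \cite[Section~4]{AGY06}.
In particular, $B_{\gamma_*}$ is positive and two distinct occurrences of~$\gamma_*$ cannot overlap.
Such a loop is obtained by placing a loop in which all letters win in turn sufficiently often between a long top loop and a long bottom loop.
Let $\Gamma$ be the set of loops at~$\pi$ that end with~$\gamma_*$ and contain it only once.

\begin{notation}
For almost every~$\lambda$, the path of~$\lambda$ factorizes uniquely as $\gamma_1\gamma_2\cdots$ with $\gamma_k \in \Gamma$.
Given a roof~$h$, we set
$$
A_k = B_{\gamma_k}, \qquad B_k = A_k \cdots A_1, \qquad h_k = B_k h, \qquad \ell_k = \|h_k\|, \qquad \xi_k = h_k/\ell_k.
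$$
Let $I^{(k)}$ be the interval of induction after $\gamma_1\cdots\gamma_k$, and $\lambda^{(k)} \in \Delta$ the normalized length vector of the induced map.
Up to horizontal scaling, $(\varphi_t)$ is also the special flow over~$T_{\lambda^{(k)}}$ with roof~$h_k$.
A \emph{$k$-tile} is an orbit segment between two consecutive visits to $I^{(k)} \times \{0\}$.
A $k$-tile of type~$\alpha$ has duration $(h_k)_\alpha$ and itinerary $\sigma_{\gamma_1}\cdots\sigma_{\gamma_k}(\alpha)$.
\end{notation}

\begin{theorem}[Known facts]\label{t:known}
Let $g \ge 2$.
There are $K \ge 1$ and $\delta_0 > 0$ with the following properties.
\begin{enumerate}
\item
For $\gamma \in \Gamma$ and $y \in \R^d_{\ge0}$, all entries of $B_\gamma y$ are at least $\|B_\gamma y\|/K$.
The matrices $B_\gamma$ and~$B_\gamma^T$ contract Hilbert's projective metric by a uniform factor.
\item
Conditionally on $\gamma_1,\ldots,\gamma_k$, the law of~$\lambda^{(k)}$ has a density between $1/K$ and~$K$ with respect to~$\PP$.
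The map $\lambda \mapsto \lambda^{(1)}$ has an ergodic invariant probability~$\widetilde\PP$, also with density between $1/K$ and~$K$.
\item
$\EE \|A_1\|^{\delta_0} < \infty$ and $\EE \|A_1^{-1}\|^{\delta_0} < \infty$.
\item
For almost every~$\lambda$, we have $\log\|A_k\| = o(k)$, and each $w \in \R^d \setminus \{0\}$ has an exponent $\lim \frac1k \log\|B_k w\|$.
Positive vectors have the largest exponent $\chi_1 > 0$.
If $E(\lambda)$ is the subspace of vectors with exponent at most~$0$, then $E(\lambda) \cap H$ has codimension at least~$2$ in~$H$.
\item
For almost every~$\lambda$, the map~$T_\lambda$ is minimal and, for each $q \ge 1$, the Birkhoff averages of a step function under~$T_\lambda^q$ converge uniformly to its mean.
\end{enumerate}
\end{theorem}

Item~(1) follows from the positivity of~$B_{\gamma_*}$.
Up to a projective change of coordinates, $\lambda \mapsto \lambda^{(1)}$ is the first return map of the induction to the simplex of~$\gamma_*$, and $\log\|A_1\|$ is within a constant of its roof function.
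Hence (2) is the usual bounded distortion property \cite[Lemma~2.1]{AF07}, and (3) is the theorem on exponential tails stated in \cite[Section~4]{AGY06}, since $\|A_1^{-1}\| = O(\|A_1\|^{d-1})$.
Item~(4) combines Oseledets' theorem with Forni's theorem~\cite{For02} that there are $g$ positive exponents on~$H$.
Item~(5) follows from unique ergodicity~\cite{Mas82,Vee82} and from the ergodicity of all powers, which is a consequence of weak mixing~\cite{AF07}.

The last definition measures the failure of balance at a given length.

\begin{definition}[Imbalance]
Fix an orbit of the special flow and a vector of weights $c \in \R^d$.
Give weight~$c_\alpha$ to the $0$-tiles of type~$\alpha$, and let $c(s,t)$ be the total weight of the $0$-tiles that end in the time interval $(s,s+t]$.
The \emph{imbalance at length~$t$} is
$$
\imb_c(t) = \sup_{s,s' \in \R} |c(s,t) - c(s',t)|.
$$
\end{definition}

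For $h = \one$ and $c = \mathbf{e}_\alpha$, the number $\imb_c(n)$ is the largest difference between the numbers of letters~$\alpha$ in two factors of length~$n$ of the itinerary.

\section{Results}\label{sec:res}

Our main result covers all permutations of genus at least two, degenerate or not.

\begin{theorem}\label{t:iet}
Let $\pi$ have genus $g \ge 2$.
Then $T_\lambda$ is topologically mixing for almost every~$\lambda$.
\end{theorem}

The points whose itinerary starts with a given factor form an interval.
So the theorem has the following form for words.

\begin{corollary}
Let $g \ge 2$.
For almost every~$\lambda$, all factors $u, v$ of the natural coding of~$T_\lambda$ and all large~$n$, there is a word~$w$ of length~$n$ such that $uwv$ is a factor.
\end{corollary}

If $h$ is proportional to a rational vector, then the special flow factors onto a periodic flow on a circle and is not topologically mixing.
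No other roof has to be excluded.

\begin{theorem}\label{t:flow}
Let $\pi$ have genus $g \ge 2$, and let $h \in \R^d_{>0}$ be a vector that is not proportional to a rational vector.
Then the special flow over~$T_\lambda$ with roof~$h$ is topologically mixing for almost every~$\lambda$.
\end{theorem}

\begin{corollary}\label{c:surf}
In every stratum of translation surfaces of genus at least two, the vertical flow of almost every surface, for the Masur-Veech measure, is topologically mixing.
\end{corollary}

\begin{proof}
By the construction of zippered rectangles~\cite{Vee82}, almost every surface is given by data $(\pi,\lambda,\tau)$, with $\tau$ in an open cone of~$\R^d$.
In these coordinates the measure class is Lebesgue's, and the vertical flow is the special flow over~$T_\lambda$ with roof $-\Omega\tau$.
This vector is proportional to a rational one only for a null set of~$\tau$.
Topological mixing is not affected by scaling $\lambda$ or~$\tau$, so Theorem~\ref{t:flow}, Remark~\ref{r:meas} and Fubini's theorem give the result.
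\end{proof}

The assumption on the genus cannot be weakened.
The next statement is a routine extension of the case of three intervals in~\cite{BC13}, and we include it for completeness.

\begin{proposition}\label{p:one}
If $\pi$ has genus one, then no $T_\lambda$ is topologically mixing.
\end{proposition}

The two theorems rest on the following imbalance property, which is proved in Section~\ref{s:imb}.
Deviations of polynomial size are known from~\cite{Zor97,For02}.
We need them for prescribed weights and at every large length.

\begin{proposition}\label{p:imb}
Let $g \ge 2$, let $h \in \R^d_{>0}$, and let $c \in \R^d \setminus \R h$.
For almost every~$\lambda$, there is $\omega > 0$ such that $\imb_c(t) = t^{\omega + o(1)}$ as $t \to \infty$, on every orbit.
\end{proposition}

Our proofs of Theorems~\ref{t:iet} and~\ref{t:flow} use compactness, and give no bound on the time after which the images of~$U$ meet~$V$.

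\section{Proofs}\label{sec:proofs}

Except in the proof of Proposition~\ref{p:one} at the very end, we assume $g \ge 2$.
The letter~$C$ denotes constants that depend only on $\pi$ and~$\gamma_*$.

\subsection{Matrices}\label{s:mat}

Let $\mathcal{M}$ be the monoid generated by the matrices $B_\gamma$, $\gamma \in \Gamma$, and let $G$ be its Zariski closure in $\mathrm{GL}_d(\R)$.
Being a closed submonoid, $G$ is a group.
Its identity component~$G^\circ$ for the Zariski topology is irreducible and open in~$G$, so $\mathcal{M} \cap G^\circ$ is Zariski dense in~$G^\circ$.

By~\cite{Rau79}, there is a path~$\zeta$ from~$\pi$ to a \emph{standard} permutation~$\pi'$.
This means that some letter~$\alpha_0$ is first for~$\pi'_t$ and last for~$\pi'_b$, and some letter~$\alpha_1$ is last for~$\pi'_t$ and first for~$\pi'_b$.
We keep $\zeta$ and~$\pi'$ fixed.

Much finer information than the next lemma is available for the action on~$H$; see~\cite{AMY18,Gut19}.
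We give a direct proof because $\one$ need not belong to~$H$.

\begin{lemma}\label{l:transv}
For all $v \in \R^d$ and $t \in \R$, the group~$G^\circ$ contains the transvection
$$
\tau_{v,t}:\ w \mapsto w + t \langle w,v \rangle\, \Omega v.
$$
\end{lemma}

\begin{proof}
If $\gamma$ is a loop at~$\pi$, then $\gamma\gamma_*$ is a concatenation of elements of~$\Gamma$.
Hence $B_\gamma = B_{\gamma_*}^{-1} B_{\gamma\gamma_*} \in G$.

The path~$\iota$ made of $d-1$ top arrows from~$\pi'$ is a loop.
Its substitution is the Arnoux-Rauzy substitution $\alpha_1 \mapsto \alpha_1$, $\beta \mapsto \beta\alpha_1$ for $\beta \ne \alpha_1$.
Since $\Omega_{\pi'}\mathbf{e}_{\alpha_1} = \one - \mathbf{e}_{\alpha_1}$, we have $B_\iota w = w + \langle w,\mathbf{e}_{\alpha_1} \rangle\, \Omega_{\pi'}\mathbf{e}_{\alpha_1}$.
Let $\zeta'$ be a path from $\pi'$ to~$\pi$, and let $v_0 = B_\zeta^T \mathbf{e}_{\alpha_1}$.
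By~(\ref{e:sympl}),
$$
\tau_{v_0,1} = B_\zeta^{-1} B_\iota B_\zeta = B_{\zeta\zeta'}^{-1} B_{\zeta\iota\zeta'} \in G.
$$
As $\tau_{v_0,1}^n = \tau_{v_0,n}$, the group~$G$ contains every $\tau_{v_0,t}$.
It thus contains $B^{-1} \tau_{v_0,t} B = \tau_{B^T v_0,t}$ for all $B \in \mathcal{M}$.
By Theorem~\ref{t:known}~(1), the direction of $B_k^T v_0$ tends to that of~$\lambda$ for almost every~$\lambda$.
So $\tau_{v,t} \in G$ for a dense set of positive vectors~$v$, and then for all~$v$, because $\tau_{v,t}$ is polynomial in~$v$.
Finally, $\{\tau_{v,t} : t \in \R\}$ is irreducible and contains the identity.
\end{proof}

The next lemma is a variant of a classical argument on products of random matrices; compare also \cite[Section~5]{AF07}.

\begin{lemma}\label{l:avoid}
Let $(\gamma'_n)_{n\ge1}$ be a stationary process with values in~$\Gamma$, in which every finite word has positive probability.
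Assume that the law of $(\gamma'_{n+1},\gamma'_{n+2},\ldots)$ given $\gamma'_1,\ldots,\gamma'_n$ is always within a fixed factor of the law of the process.
Let $(D_\gamma)_{\gamma\in\Gamma}$ be matrices generating a Zariski dense submonoid of~$G$.
Let $F$ be a subspace of~$\R^d$, depending measurably on the process, such that almost surely
$$
F(\gamma'_2,\gamma'_3,\ldots) = D_{\gamma'_1} F(\gamma'_1,\gamma'_2,\ldots)
$$
and $F \cap H$ has codimension at least~$r$ in~$H$.
Then each subspace~$L$ of dimension~$r$ satisfies $L \cap F = \{0\}$ almost surely.
\end{lemma}

\begin{proof}
Let $p(L)$ be the probability that $L \cap F \ne \{0\}$.
This condition is closed in~$L$, so $p$ is upper semicontinuous by Fatou's lemma.
Suppose that $p(L) > 0$.
By martingale convergence, there is a sequence $(\gamma'_n)$ along which the conditional probability of $L \cap F \ne \{0\}$ tends to~$1$.
Then $p(D_{\gamma'_n} \cdots D_{\gamma'_1} L) \to 1$, and compactness gives a subspace~$L'$ with $p(L') = 1$.
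By equivariance, $p(DL') = 1$ for all~$D$ in the countable monoid generated by the~$D_\gamma$.

Hence some value of~$F$, satisfying the assumption on the codimension, meets all these subspaces~$DL'$ non-trivially.
This is a Zariski closed condition on~$D$, so it holds for all $D \in G$.
Choose $L'' \in GL'$ such that $\dim(L'' \cap F)$ is minimal, and take $w \ne 0$ in $L'' \cap F$.
The image of~$L''$ in $\R^d/F$ has dimension less than~$r$, so $H \not\subset L'' + F$.
We can therefore choose $v$ with $\langle w,v \rangle \ne 0$ and $\Omega v \notin L'' + F$.
For $y \in L''$, we have $\tau_{v,1}\, y \in F$ if and only if $y \in F$ and $\langle y,v \rangle = 0$.
Thus $\tau_{v,1} L''$ meets~$F$ in a smaller dimension, which contradicts minimality by Lemma~\ref{l:transv}.
\end{proof}

We apply this once to the future and once to the past of the directive sequence.

\begin{lemma}\label{l:two}
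\leavevmode
\begin{enumerate}
\item For each plane~$L$, we have $L \cap E(\lambda) = \{0\}$ for almost every~$\lambda$.
\item For each roof~$h$, every weak limit point of the laws of the vectors~$\xi_k$ gives measure zero to each subspace of dimension~$3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under~$\widetilde\PP$, the process $(\gamma_n)$ is stationary.
By Theorem~\ref{t:known}~(2), the probability of a concatenation of two words is within a fixed factor of the product of their probabilities.
So Lemma~\ref{l:avoid} applies to this process and to its time reversal.
For~(1), take $D_\gamma = B_\gamma$, $F = E(\lambda)$ and $r = 2$.

For~(2), extend the process to all $n \in \Z$.
By Theorem~\ref{t:known}~(1), the normalized vectors $A_0 A_{-1} \cdots A_{-n} h$ converge to a random vector~$\xi$.
Hence, under~$\widetilde\PP$, the law of~$\xi_k$ tends to the law of~$\xi$.
Apply Lemma~\ref{l:avoid} to $(\gamma_0,\gamma_{-1},\ldots)$, with $D_\gamma = B_\gamma^{-1}$, $F = \R\xi$ and $r = 3 \le 2g-1$.
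It shows that $\xi$ almost surely avoids a given subspace of dimension~$3$.
We conclude by $\PP \le K\widetilde\PP$.
\end{proof}

For a plane~$L$, put $\mm(B,L) = \min\{\|Bw\| : w \in L,\ \|w\| = 1\}$.

\begin{lemma}\label{l:expand}
There are $\delta \in (0,\delta_0]$ and $\kappa > 0$ such that, for all planes~$L$ and all $k \ge 0$,
$$
\EE\, \mm(B_k,L)^{-\delta} \le C e^{-\kappa k}.
$$
In particular, $\mm(B_k,L) \to \infty$ almost surely.
\end{lemma}

\begin{proof}
Let $0 < \chi < \chi'$ be smaller than all positive exponents.
We claim that
$$
p_k = \sup_L \PP\big(\mm(B_k,L) < e^{\chi k}\big)
$$
tends to~$0$.
By compactness, it suffices to consider planes~$L_k$ converging to a plane~$L$ along a subsequence.
Let $E_k$ be the span of the right singular vectors of~$B_k$ with singular values at most~$e^{\chi' k}$.
By Oseledets' theorem, $E_k \to E(\lambda)$ almost surely.
By Lemma~\ref{l:two}~(1), the unit vectors of~$L_k$ eventually stay at a distance from~$E_k$ that is bounded below.
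So almost surely $\mm(B_k,L_k) \ge e^{\chi k}$ for large~$k$ in the subsequence, and the claim follows.

We have $\mm(B,L)^{-1} \le \|B^{-1}\|$.
By Theorem~\ref{t:known}~(2) and~(3), $\EE\|B_n^{-1}\|^{\delta_0} \le C_0^n$ for some~$C_0$.
Fix $R$ with $e^{-R\chi} < 1/(4K)$.
For $n \ge 2R/\delta_0$, put $\delta = R/n$ and $u_k = \sup_L \EE\,\mm(B_k,L)^{-\delta}$, which is finite.
The inequalities of Cauchy-Schwarz and Jensen give
$$
u_n \le e^{-R\chi} + p_n^{1/2} \big(\EE\|B_n^{-1}\|^{2R/n}\big)^{1/2} \le e^{-R\chi} + p_n^{1/2}\, C_0^{R/\delta_0}.
$$
Fix $n$ so large that $Ku_n \le 1/2$.
Since $\mm(B'B,L) \ge \mm(B',BL)\,\mm(B,L)$, Theorem~\ref{t:known}~(2) yields $u_{k+n} \le K u_k u_n \le u_k/2$ for all~$k$.
\end{proof}

\subsection{Imbalances}\label{s:imb}

\begin{proof}[Proof of Proposition~\ref{p:imb}]
Let $\rho = \langle c,\lambda \rangle / \langle h,\lambda \rangle$ and $w = c - \rho h$.
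This is a non-zero vector of the fixed plane spanned by $c$ and~$h$.
By Lemma~\ref{l:two}~(1), it almost surely has an exponent $\chi > 0$.
Put $\omega = \chi/\chi_1$, and
$$
S(s,t) = c(s,t) - \rho t, \qquad D(t) = \sup\{|S(s,t')| : s \in \R,\ 0 \le t' \le t\}.
$$
The quantity~$S$ is additive over adjacent intervals, and its value on a $k$-tile of type~$\alpha$ is $(B_k w)_\alpha$.

We first show that $D(t) = t^{\omega+o(1)}$.
Let $k$ be maximal with $\ell_k \le t$, so that $k \sim \chi_1^{-1} \log t$.
By minimality, the orbit contains $k$-tiles of all types.
Thus $D(t) \ge \|B_k w\|/d = t^{\omega+o(1)}$.
Now let $k \ge 1$ be minimal with $\ell_k > Kt$; again $k \sim \chi_1^{-1}\log t$.
An interval of length at most~$t$ contains no $k$-tile.
We desubstitute it, by grouping the complete $l$-tiles that it contains into complete $(l+1)$-tiles, for $l = 0,1,\ldots$
Each step leaves out at most $d\|A_{l+1}\|$ tiles at each end.
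Therefore
$$
D(t) \le O(1) + \sum_{l<k} 2d\, \|A_{l+1}\|\, \|B_l w\| = t^{\omega+o(1)}.
$$

Clearly $\imb_c(t) \le 2D(t)$.
For the converse, fix~$t$.
By Theorem~\ref{t:known}~(5), the averages $\frac1n \sum_{i<n} S(s+it,t) = \frac1n S(s,nt)$ tend to~$0$.
Hence $|S(s,t)| \le \imb_c(t)$ for all~$s$.
Cutting an interval into pieces of length~$t$ and a remainder, we obtain, for every $\varepsilon > 0$,
$$
D(t^{1+\varepsilon}) \le t^\varepsilon \imb_c(t) + D(t).
$$
Since $D(t) = t^{\omega+o(1)}$, this gives $\imb_c(t) \ge t^{\omega-\varepsilon}$ for all large~$t$.
\end{proof}

\subsection{Balances}\label{s:bal}

From now on we fix a roof~$h$, two letters $\alpha_U, \alpha_V$, and non-empty left-closed, right-open intervals $J_U \subset [0,h_{\alpha_U})$ and $J_V \subset [0,h_{\alpha_V})$.
We assume that one of the following holds:
\begin{enumerate}
\item[(A)] $h$ is not proportional to a rational vector;
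\item[(B)] $h = B\one$ for some $B \in \mathcal{M}$, and $J_V$ has integer endpoints.
\end{enumerate}
For each~$\lambda$, put $U = I_{\alpha_U} \times J_U$ and $V = I_{\alpha_V} \times J_V$.
Our goal is to show that the set
$$
\mathcal{B} = \{\lambda \in \Delta :\ \varphi_t U \cap V = \emptyset \ \mbox{for arbitrarily large}\ t\}
$$
has measure zero.

If $\lambda^0$ is a positive integer vector, then $T_{\lambda^0}$ permutes the \emph{cells} $[i,i+1)$, $0 \le i < \|\lambda^0\|$.
We denote a cycle of this permutation and the word read along it, from some starting cell, by the same symbol.
The Parikh vectors of the cycles add up to~$\lambda^0$.
Any two cycles $a, b$ satisfy
\begin{equation}\label{e:iso}
\langle \Omega[a],[b] \rangle = 0.
\end{equation}
Indeed, count the pairs made of a cell of~$a$ and a cell of~$b$ to its right.
Applying $T_{\lambda^0}$ does not change this number, while the definition of~$\Omega$ shows that the change is $\pm\langle \Omega[a],[b] \rangle$.

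Let $\mu^0 = (\pi_t(\alpha) - \pi_b(\alpha))_\alpha$.
By irreducibility, the sum of its entries over a proper non-empty initial segment is positive for the order~$\pi_b$ and negative for the order~$\pi_t$.
So all entries of $\Omega\mu^0$ are at least~$1$.
In particular, $\langle \Omega\mu^0,[a] \rangle > 0$, and thus $\Omega[a] \ne 0$, for every cycle~$a$.

\begin{definition}[Configurations]
A \emph{configuration} is a positive integer vector~$\lambda^0$ together with a coloring of its cycles by two colors, both used, such that $\Omega[a]$ and $\Omega[b]$ are linearly independent whenever $a$ and~$b$ have different colors.
We then call $(a,b)$ a \emph{mixed pair}.
\end{definition}

\begin{example}
Let $\pi$ reverse four letters, and let $\lambda^0 = \one$.
The cycles are $14$ and~$23$, with $\Omega[14] = (1,0,0,-1)$ and $\Omega[23] = (2,1,-1,-2)$.
Giving them different colors defines a configuration.
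\end{example}

\begin{lemma}\label{l:conf}
Configurations exist.
If $\lambda^0$ is a configuration and $D = B_\gamma \in \mathcal{M}$, then $D^T\lambda^0$ is a configuration whose mixed pairs are the pairs $(\sigma_\gamma(a),\sigma_\gamma(b))$, where $(a,b)$ is a mixed pair of~$\lambda^0$.
\end{lemma}

\begin{proof}
The image under $\Omega_{\pi'}$ of the hyperplane $\{\lambda'_{\alpha_0} = \lambda'_{\alpha_1}\}$ has dimension at least $2g-1 \ge 3$.
So this hyperplane contains a positive integer vector~$\lambda'$ with $\Omega_{\pi'}\lambda' \notin \R\,\Omega_{\pi'}[\alpha_0\alpha_1]$.
The exchange with data $(\pi',\lambda')$ swaps its first and last intervals, so $\alpha_0\alpha_1$ is one of its cycles.
Then $a_0 = \sigma_\zeta(\alpha_0\alpha_1)$ is a cycle of $\lambda^0 = B_\zeta^T\lambda'$, and $\Omega\lambda^0 \notin \R\,\Omega[a_0]$ by~(\ref{e:sympl}).
Give one color to the cycles~$a$ with $\Omega[a] \in \R\,\Omega[a_0]$, and the other color to the rest.
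Both colors are used, because $\lambda^0$ is the sum of the vectors~$[a]$.

For the second statement, $T_{\lambda^0}$ is induced by $T_{D^T\lambda^0}$, so $\sigma_\gamma$ gives a bijection between their cycles.
Moreover $\Omega[\sigma_\gamma(a)] = \Omega D^T[a] = D^{-1}\Omega[a]$.
\end{proof}

Near a configuration, we can make the orbits drift slowly from one cycle to another.

\begin{lemma}\label{l:pass}
There is an integer~$n_0$ with the following property.
For each configuration~$\lambda^0$ and each~$n_1$, there is a non-empty open set $O \subset \Delta$ such that, for almost every $\lambda \in O$, each two-sided orbit of~$T_\lambda$ is cut into consecutive colored blocks, called \emph{passages}, as follows.
\begin{enumerate}
\item
Each passage has at least $n_1$ letters.
After deleting $n_0$ letters at each end, it is a factor of a power of a cycle of the same color.
\item
Both colors occur infinitely often in both directions.
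\item
For all large~$j$, each $j$-tile is a union of passages.
The sequence of their colors depends only on the type of the tile, and the first color is the same for all types.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $C_1$ and an open neighborhood of~$\mu^0$ in which $\|\mu\| < C_1$ and $1/2 < (\Omega\mu)_\alpha < C_1$ for all~$\alpha$.
Put $n_0 = \lceil 2C_1 \rceil$.
Fix a small $\varepsilon > 0$, and let $O$ consist of the normalizations of the vectors $\lambda = \lambda^0 + \varepsilon\mu$, with $\mu$ in this neighborhood.
We work with~$\lambda$ before normalization.

Modulo~$1$, the map~$T_\lambda$ adds $\varepsilon(\Omega\mu)_\alpha \in (\varepsilon/2, C_1\varepsilon)$ to the points of~$I_\alpha$.
Start a new passage whenever the fractional part decreases.
Each passage has between $1/(C_1\varepsilon) - 1$ and $2/\varepsilon + 1$ points.
Except for the first and last $n_0$ of them, these points are at distance at least $C_1\varepsilon$ from~$\Z$.
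The endpoints of the intervals~$I_\alpha$ for $\lambda$ and for~$\lambda^0$ differ by less than~$C_1\varepsilon$.
Hence such a point~$x$ lies in a cell and has the same letter for both maps, and $T_\lambda x$ lies in the same cell as~$T_{\lambda^0}x$.
So these points follow a cycle, whose color we give to the passage.
This proves~(1) for small~$\varepsilon$.
By minimality, each half-orbit visits the middle half of each cell, which gives~(2).

Let $j$ be so large that $I^{(j)} \subset [0,\varepsilon/2)$ and that $T_\lambda^n$ is a translation on~$I^{(j)}$ for all $n \le 2/\varepsilon + 1$.
Every visit to~$I^{(j)}$ starts a passage, so $j$-tiles are unions of passages.
Let $x, x'$ be the starting points of two $j$-tiles of the same type, with itinerary $\beta_0\beta_1\cdots$.
Up to and including the return to~$I^{(j)}$, their orbits differ by the constant $x - x'$, and $|x-x'| < \varepsilon/2$.
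The lift $x + \varepsilon\sum_{i<n} (\Omega\mu)_{\beta_i}$ of the fractional part runs from $[0,\varepsilon/2)$ to $[r,r+\varepsilon/2)$, where $r$ is the number of passages.
So $r$ is the same for~$x'$.
For $1 \le i \le r$, take a time at which this lift is within $C_1\varepsilon$ of $i - 1/2$.
Both orbits are then in their $i$-th passage and in the middle half of the same cell.
Hence these passages have the same color.
The same argument applies to the first passages of any two points of~$I^{(j)}$, which proves~(3).
\end{proof}

A function~$f$ on~$X$ is \emph{vertical} if its value at $(x,s) \in I_\alpha \times [0,h_\alpha)$ depends only on $\alpha$ and~$s$.
The indicator functions $1_U$ and~$1_V$ are vertical.
For a word~$w$, put $|w|_k = \langle h_k,[w] \rangle$.
Let $f_{k,w}$ be the function on $[0,|w|_k)$ obtained by reading~$f$ along successive $k$-tiles whose types spell~$w$.
The word~$w$ need not occur in an orbit.

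\begin{definition}[Transversality]
Extend $(1_U)_{k,a}$ and $(1_V)_{k,b}$ periodically to~$\R$.
A configuration is \emph{$N$-transverse at level~$k$} if, for each mixed pair $(a,b)$ and all $s, s' \in \R$, there is $t \in [0,N|a|_k)$ such that
$$
(1_U)_{k,a}(s+t) = (1_V)_{k,b}(s'+t) = 1.
$$
\end{definition}

This property depends only on $\gamma_1,\ldots,\gamma_k$.
A single level at which it holds can decide all large times.

\begin{proposition}\label{p:bal}
For each configuration~$\lambda^0$ and each $N \ge 1$, there is a non-empty open set $O \subset \Delta$ such that the following holds for almost every~$\lambda$.
If, for some $k \ge 1$, the configuration is $N$-transverse at level~$k$ and $\lambda^{(k)} \in O$, then $\lambda \notin \mathcal{B}$.
\end{proposition}

\begin{proof}
Let $n_2 = N\|\lambda^0\| + 2n_0$, and let $O$ be given by Lemma~\ref{l:pass} with $n_1 = 10Kn_2$.
Assume that $k$ is as in the statement, and put $R = n_2\ell_k$.
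Fix $x \in X$.
The passages of~$T_{\lambda^{(k)}}$ cut the time axis of the orbit of~$x$ into colored intervals.
Call this partition~$\mathcal{P}$.
Since $k$-tiles last between $\ell_k/K$ and~$\ell_k$, each interval of~$\mathcal{P}$ has length at least~$10R$.
Let $\cdots < s_0 < s_1 < \cdots$ be the \emph{switches}, that is, the times at which the color changes.

Let $t > 0$ satisfy $\varphi_t U \cap V = \emptyset$.
We claim that an interval of~$\mathcal{P}$ and an interval of $\mathcal{P} - t$ with different colors cannot share a subinterval of length~$R$.
If they did, remove a length $n_0\ell_k$ at each end of it.
On what remains, $s \mapsto 1_U(\varphi_s x)$ and $s \mapsto 1_V(\varphi_{s+t}x)$ are translates of the periodic functions $(1_U)_{k,a}$ and $(1_V)_{k,b}$, for a mixed pair $(a,b)$.
The remaining length is $N\|\lambda^0\|\ell_k \ge N|a|_k$.
Transversality then gives $s$ with $\varphi_s x \in U$ and $\varphi_{s+t}x \in V$, a contradiction.

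It follows that each switch~$s_i$ is within $2R$ of a switch of $\mathcal{P} - t$.
Otherwise $\mathcal{P} - t$ has constant color on $[s_i-2R,s_i+2R]$, and the two colorings disagree on one half of this interval.
That half lies in one interval of~$\mathcal{P}$ and meets at most two intervals of $\mathcal{P} - t$, contrary to the claim.
In the same way, each switch of $\mathcal{P} - t$ is within $2R$ of a switch of~$\mathcal{P}$.
Switches are at least $10R$ apart, so this matching is an increasing bijection.
Thus there is an integer~$m$ such that
$$
|s_{i+m} - s_i - t| \le 2R \quad \mbox{for all}\ i \in \Z.
$$
This gives the announced balance property:
\begin{equation}\label{e:bal}
\mbox{every interval $(s,s+t]$ contains between $m-1$ and $m+1$ switches.}
\end{equation}

Fix $j > k$, independently of~$t$, so large that Lemma~\ref{l:pass}~(3) applies to the $j$-tiles.
Count the switches in a $j$-tile, including its end and excluding its beginning.
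The result~$c_\alpha$ depends only on the type~$\alpha$ of the tile, and $c = (c_\alpha)$ is a non-zero integer vector.
We have $c \notin \R h_j$.
In case~(A), this holds because $h_j$ is not proportional to a rational vector.
In case~(B), $h_j$ is a primitive integer vector, so $c \in \R h_j$ would force $c_\alpha \ge (h_j)_\alpha$, whereas every passage lasts longer than one unit of time.

Consider the imbalance with weights~$c$ for the flow over~$T_{\lambda^{(j)}}$ with roof~$h_j$.
The number of switches in $(s,s+t]$ differs from $c(s,t)$ by at most~$2\|c\|$.
So (\ref{e:bal}) gives $\imb_c(t) \le 2 + 4\|c\|$.
There are countably many choices of $(\gamma_1,\ldots,\gamma_j,c)$.
By Theorem~\ref{t:known}~(2), we may therefore assume that $\lambda^{(j)}$ satisfies the conclusion of Proposition~\ref{p:imb} for $h_j$ and~$c$.
Then $t$ is bounded, and $\lambda \notin \mathcal{B}$.
\end{proof}

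\subsection{Resonances}\label{s:res}

It remains to find transverse levels.
Two periodic functions can avoid each other for a long time only if they have nearly common frequencies, so we study where the spectrum of~$1_V$ lies.

A \emph{$k$-band} is an interval $W = [i/\ell_k,(i+1)/\ell_k)$ with $i \in \Z$, and $\theta_W$ is its left endpoint.
We use the Fourier transform $\hat\psi(\theta) = \int \psi(s)\, e(-\theta s)\, ds$.
For a bounded vertical function~$f$, let $\hat f_{k,w}$ be the transform of~$f_{k,w}$ extended by zero.
For $S \subset \R$, put
$$
M^f_k(S) = \ell_k^{-2} \sum_{W} \sum_{\alpha\in\mathcal{A}}\ \sup_{\theta \in W \cap S} |\hat f_{k,\alpha}(\theta)|^2,
$$
where $W$ runs over the $k$-bands and an empty supremum is~$0$.
This set function is monotone and countably subadditive, and it is additive on unions of $k$-bands.

\begin{lemma}\label{l:sieve}
Let $f$ be vertical with $|f| \le 1$, and let $1 \le l \le k$.
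\begin{enumerate}
\item $M_k^f(\R) \le C$.
\item $M_k^f(W) \le C M_l^f(W)$ for each $l$-band~$W$.
\item For each $k$-band~$W$ and each non-empty word~$w$, with $p = |w|_k$,
$$
p^{-2} \sum_{\theta \in W \cap p^{-1}\Z} |\hat f_{k,w}(\theta)|^2 \le C M_k^f(W).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We start with a form of the Plancherel-P\'olya inequality.
Let $\Psi$ be supported in $[0,p]$, with $|\Psi| \le 1$, and let $J_i = [i/p,(i+1)/p)$.
Since $\sup_{J_i} |\hat\Psi|^2 \le 2p \int_{J_i} |\hat\Psi|^2 + 2p^{-1} \int_{J_i} |\hat\Psi'|^2$, Plancherel's formula gives
\begin{equation}\label{e:pp}
\sum_{i\in\Z} \sup_{J_i} |\hat\Psi|^2 \le Cp^2.
\end{equation}
With $p = \ell_k$, this proves~(1).

Now let $W$ be an $l$-band, let $w$ be a word, and let $p \ge |w|_l$.
Write $\hat f_{l,w} = \sum_\alpha \hat f_{l,\alpha} P_\alpha$, where $P_\alpha(\theta) = \sum_t e(-\theta t)$ and $t$ runs over the starting times of the tiles of type~$\alpha$.
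Let $\psi(s) = e(\theta_W s)$ on $[0,\ell_l/(2K))$ and $\psi = 0$ elsewhere.
Then $|\hat\psi| \ge \ell_l/(4K)$ on~$W$.
As $l$-tiles last at least $\ell_l/K$, the function $\Psi_\alpha = \sum_t \psi(\cdot - t)$ is bounded by~$1$ and supported in $[0,p]$.
Its transform is $\hat\psi P_\alpha$.
By the Cauchy-Schwarz inequality, $|\hat f_{l,w}|^2 \le C M_l^f(W) \sum_\alpha |\hat\Psi_\alpha|^2$ on~$W$.
Hence (\ref{e:pp}) gives
$$
p^{-2} \sum_{i\in\Z}\ \sup_{W \cap J_i} |\hat f_{l,w}|^2 \le C M_l^f(W).
$$
For~(2), take $w = \sigma_{\gamma_{l+1}}\cdots\sigma_{\gamma_k}(\alpha)$ and $p = \ell_k$, and sum over~$\alpha$.
For~(3), take $l = k$ and $p = |w|_k$.
\end{proof}

From now on $f = 1_V - \rho_V$, where $\rho_V$ is the normalized area of~$V$, and $M_k = M_k^f$.
The number $\rho_V$ depends on all of~$\lambda$.
However,
$$
M_k \le \overline{M}_k := 2M_k^{1_V} + 2M_k^{1_X},
$$
where $\overline{M}_k$ depends only on $\gamma_1,\ldots,\gamma_k$ and satisfies $\overline{M}_k(\R) \le C$.

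For almost every~$\lambda$, and every~$\theta$ with $\theta h \in \Q^d$, we have
\begin{equation}\label{e:tw}
\lim_{t\to\infty} \frac1t \int_0^t f(\varphi_s x)\, e(-\theta s)\, ds = 0 \quad \mbox{uniformly in}\ x.
\end{equation}
In case~(A), only $\theta = 0$ is concerned, and this follows from Theorem~\ref{t:known}~(5).
In case~(B), $\theta$ is rational, the flow is the special flow over $T_{B^T\lambda}$ with roof~$\one$, and $f$ is a step function of the base point.
We then apply the same item with $q$ the denominator of~$\theta$.

For $q \ge 1$ and $0 < \eta < 1$, call a $k$-band~$W$ \emph{$(q,\eta)$-resonant} if there are $\theta \in \R$ and $n \in q^{-1}\Z^d$ such that
\begin{equation}\label{e:wit}
|\theta - \theta_W| \le q/\ell_k \quad \mbox{and} \quad \|\theta h_k - n\| < \eta.
\end{equation}
Let $R_k(q,\eta)$ be the union of these bands.
We bound its mass by tracing each resonance back to the first level at which it is visible.

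\begin{lemma}\label{l:res}
For each integer $q \ge 1$, there is $C_q$ such that, for all $\eta \in (0,1)$,
$$
\limsup_{k\to\infty}\ \EE\, M_k\big(R_k(q,\eta)\big) \le C_q\, \eta^\delta.
$$
\end{lemma}

\begin{proof}
Given $(\theta,n)$ as in~(\ref{e:wit}), put
$$
n_l = (A_k \cdots A_{l+1})^{-1} n \in q^{-1}\Z^d, \qquad y_l = \theta h_l - n_l \qquad (1 \le l \le k).
$$
Then $y_l = A_l y_{l-1}$ and $\|y_k\| < \eta$.
The \emph{origin} of $(\theta,n)$ is the smallest $l \ge 1$ with $\|y_l\| < 1$.
Let $R_{k,l}$ be the union of the $k$-bands that satisfy~(\ref{e:wit}) for some $(\theta,n)$ of origin~$l$.
These sets cover $R_k(q,\eta)$.

Assume first $l \ge 2$.
For an $l$-band~$W'$, let $\mathcal{N}(W')$ be the set of $n' \in q^{-1}\Z^d$ with $\|n' - \theta_{W'}h_l\| < q+3$.
Its cardinality is bounded in terms of $q$ and~$d$.
For each such~$n'$, choose a plane $L(n')$ containing $h_l$ and~$n'$.
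These objects depend only on $\gamma_1,\ldots,\gamma_l$.

Suppose that $W'$ meets a band of~$R_{k,l}$, with associated pair $(\theta,n)$.
Then $|\theta - \theta_{W'}| \le (q+2)/\ell_l$, so $n_l \in \mathcal{N}(W')$ and $y_l \in L(n_l)$.
By the minimality of~$l$, we have $\|y_{l-1}\| \ge 1$, hence $\|y_l\| \ge 1/\|A_l^{-1}\|$.
Therefore
$$
\mm\big(A_k \cdots A_{l+1}, L(n_l)\big) < \eta\, \|A_l^{-1}\|.
$$
By Lemma~\ref{l:expand}, Theorem~\ref{t:known}~(2) and Markov's inequality,
$$
\PP\big(W' \cap R_{k,l} \ne \emptyset \bigm| \gamma_1,\ldots,\gamma_l\big) \le C'_q\, \eta^\delta\, \|A_l^{-1}\|^\delta\, e^{-\kappa(k-l)}.
$$
By Lemma~\ref{l:sieve}~(2), $M_k(R_{k,l})$ is at most $C$ times the sum of $\overline{M}_l(W')$ over the $l$-bands that meet~$R_{k,l}$.
These weights depend only on $\gamma_1,\ldots,\gamma_l$, and their total is bounded.
Also $\EE\|A_l^{-1}\|^\delta \le C$.
Thus $\EE\, M_k(R_{k,l}) \le C''_q\, \eta^\delta e^{-\kappa(k-l)}$, and the sum over $2 \le l \le k$ is at most $C_q\eta^\delta$.

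It remains to treat $l = 1$.
By dominated convergence, it suffices to show that $M_k(R_{k,1}) \to 0$ almost surely.
Let $\varepsilon > 0$, and let $J$ be a finite union of $1$-bands with $M_1(\R \setminus J) < \varepsilon$.
Then $M_k(\R \setminus J) \le C\varepsilon$ for all~$k$.
For the bands of~$R_{k,1}$ that meet~$J$, the number~$\theta$ is bounded, so $n_1$ lies in a finite set independent of~$k$.
If $n_1 \notin \R h_1$ and $L$ is the plane spanned by $n_1$ and~$h_1$, then
$$
\|y_k\| \ge \mm(A_k \cdots A_2, L)\, \dist(n_1,\R h_1).
$$
The right-hand side tends to infinity almost surely by Lemma~\ref{l:expand}, as only countably many planes are involved.
So, for large~$k$, we have $n_1 = \theta_0 h_1$, where $\theta_0$ lies in a finite set and $\theta_0 h \in \Q^d$.
Moreover $|\theta - \theta_0|\,\ell_k = \|y_k\| < 1$.

Hence $R_{k,1} \cap J$ is covered by a bounded number of $k$-bands, each within $(q+2)/\ell_k$ of such a~$\theta_0$.
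On these bands, $\hat f_{k,\alpha}(\theta') = o(\ell_k)$ uniformly in~$\theta'$.
To see this, cut the tile into pieces of a large fixed length.
On each piece $e((\theta'-\theta_0)s)$ is asymptotically constant, and (\ref{e:tw}) applies.
Thus $\limsup_k M_k(R_{k,1}) \le C\varepsilon$, as required.
\end{proof}

Let $\mathcal{K}$ be the compact set of vectors of~$\Delta$ with all entries at least~$1/K$.
On $\mathcal{K} \times \R^d/\Z^d$, define measures~$\nu_k$ by
$$
\int \Phi\, d\nu_k = \EE \sum_{W} M_k(W)\, \Phi(\xi_k,\theta_W h_k),
$$
where $W$ runs over the $k$-bands.
Their masses are bounded.
We fix a subsequence along which they converge weakly to a finite measure~$\nu$.
Call a pair $(\xi,z)$ \emph{irrational} if $\xi$ lies in no rational subspace of dimension~$3$ and $z \notin \Q^d + \R\xi$.

\begin{lemma}\label{l:nu}
For the measure~$\nu$, almost every pair $(\xi,z)$ is irrational.
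\end{lemma}

\begin{proof}
The first marginal of~$\nu_k$ is at most $C$ times the law of~$\xi_k$.
So the condition on~$\xi$ follows from Lemma~\ref{l:two}~(2).
The set of pairs such that $\dist(z + s\xi, q^{-1}\Z^d) < \eta$ for some $|s| \le q$ is open, and its $\nu_k$-measure is $\EE\, M_k(R_k(q,\eta))$.
By Lemma~\ref{l:res}, its $\nu$-measure is at most $C_q\eta^\delta$.
Let $\eta \to 0$, and take the union over~$q$.
\end{proof}

\subsection{Mixing}\label{s:mix}

We now choose a configuration whose mixed pairs have few common frequencies.
Call a pair of vectors $(u,v)$ \emph{isotropic} if $\langle \Omega u,v \rangle = 0$ and $\Omega u, \Omega v$ are linearly independent.
By~(\ref{e:iso}), the Parikh vectors of a mixed pair form an isotropic pair.

\begin{lemma}\label{l:arith}
There is a sequence $(D_i)$ in~$\mathcal{M}$ with the following property.
Let $(u,v)$ be an isotropic pair of integer vectors, and let $(\xi,z)$ be irrational.
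Then, for all large~$i$, there is no $s \in \R$ for which $\langle z + s\xi, D_i^T u \rangle$ and $\langle z + s\xi, D_i^T v \rangle$ are both integers.
\end{lemma}

\begin{proof}
Enumerate the polynomials with rational coefficients that do not vanish identically on~$G^\circ$.
As $G^\circ$ is irreducible and $\mathcal{M} \cap G^\circ$ is Zariski dense in it, there is $D_i \in \mathcal{M} \cap G^\circ$ at which none of the first~$i$ vanishes.

Lift $z$ to~$\R^d$, and view $\xi$ and~$z$ as linear forms.
For $x, y \in \Q^d$, define an element of the third exterior power of the $\Q$-vector space~$\R$ by
$$
P(x,y) = \xi(x) \wedge \xi(y) \wedge \big(z(x)\xi(y) - z(y)\xi(x)\big).
$$
If $z + s\xi$ takes integer values $m, n$ at $x, y$, then the third factor equals $m\xi(y) - n\xi(x)$, so $P(x,y) = 0$.
The values of~$P$ lie in a finite-dimensional $\Q$-space.
In a basis of that space, the coordinates of~$P$ are polynomials with rational coefficients, and we use them to extend $P$ to real vectors.
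By the choice of $(D_i)$, it is enough to prove that $D \mapsto P(D^Tu,D^Tv)$ does not vanish identically on~$G^\circ$.
Suppose that it does.

We first show that the transposes of the elements of~$G^\circ$ act transitively on isotropic pairs.
We have $\tau_{w,t}^T\, x = x + t\langle \Omega w,x \rangle w$.
If $\langle \Omega x',x \rangle \ne 0$, then such a map with $w = x' - x$ sends $x$ to~$x'$.
Let $Y$ be a subspace, and let $Y_0$ be the radical of the form $\langle \Omega\,\cdot,\cdot \rangle$ restricted to~$Y$.
Any two vectors of $Y \setminus Y_0$ pair non-trivially with a common vector of~$Y$.
So they are related by two such maps with $w \in Y$.
Apply this first to $Y = \R^d$, where $Y_0 = \ker\Omega$.
Then apply it to $Y = x^\perp := \{y : \langle \Omega x,y \rangle = 0\}$, for $\Omega x \ne 0$.
Here $Y_0 = \{y : \Omega y \in \R\,\Omega x\}$, and the maps with $w \in Y$ fix~$x$.
Transitivity now follows from Lemma~\ref{l:transv}.

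Thus $P$ vanishes on all isotropic pairs.
Since $g \ge 2$, the radical of~$x^\perp$ is a proper subspace of it.
By continuity, $P(x,y) = 0$ whenever $\Omega x \ne 0$ and $y \in x^\perp$.

Fix a positive rational vector~$x$ with $\Omega x \ne 0$.
Put $\xi' = \xi/\xi(x)$ and $z' = z - z(x)\xi'$.
For $y \in x^\perp \cap \Q^d$, the equation $P(x,y) = 0$ says that $1$, $\xi'(y)$ and $z'(y)$ are linearly dependent over~$\Q$.
View $\xi'$ and~$z'$ as $\Q$-linear maps from $x^\perp \cap \Q^d$ to~$\R/\Q$.
Whenever $\xi'(y) \ne 0$ in~$\R/\Q$, we then have $z'(y) = r_y\, \xi'(y)$ with $r_y \in \Q$.
If $\xi'(y)$ and $\xi'(y')$ are independent, then $r_y = r_{y+y'} = r_{y'}$.
The entries of~$\xi$ span a $\Q$-space of dimension at least~$4$, so the map~$\xi'$ has rank at least~$2$.
Hence $r_y$ is a constant~$r$, and the form $z' - r\xi'$ takes rational values on $x^\perp \cap \Q^d$.
This implies
$$
z \in \R\xi + \Q^d + \R\,\Omega x.
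$$

Use this for two vectors $x_1, x_2$ with $\Omega x_1, \Omega x_2$ independent, and write $z = s_j\xi + n_j + t_j\Omega x_j$ for $j = 1,2$.
Then $(s_1 - s_2)\xi$ lies in the span of the rational vectors $n_1 - n_2$, $\Omega x_1$ and~$\Omega x_2$, so $s_1 = s_2$.
Thus $t_1\Omega x_1 - t_2\Omega x_2$ is rational, and $t_1 \in \Q$.
We obtain $z \in \Q^d + \R\xi$, a contradiction.
\end{proof}

\begin{proposition}\label{p:trans}
For each $\varepsilon > 0$, there are a configuration and an integer~$N$ such that, for infinitely many~$k$, the configuration is $N$-transverse at level~$k$ with probability at least $1 - \varepsilon$.
\end{proposition}

\begin{proof}
Every $1$-tile crosses $U$ and~$V$, because $A_1$ is positive.
So any concatenation of $1$-tiles spends a proportion at least $|J_U|/\ell_1$ of its time in~$U$, and $\rho_V \ge |J_V|/\ell_1$.
Choose $\rho > 0$ such that both bounds are at least~$\rho$ with probability at least $1 - \varepsilon/2$.

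Take a configuration~$\lambda^0$ and put $\Lambda = K\|\lambda^0\|$.
By Lemma~\ref{l:conf}, each $D_i^T\lambda^0$ is a configuration.
At any level $k \ge 1$, its cycles have durations $\langle D_ih_k,[a] \rangle$, where $a$ is a cycle of~$\lambda^0$.
By Theorem~\ref{t:known}~(1), the ratio of two of these durations is at most~$\Lambda$, whatever $i$ and~$k$ are.

Let $\varepsilon' > 0$ be small in terms of $\varepsilon$, $\rho$ and~$\Lambda$.
For $\eta \ge 0$, let $\mathcal{Z}_i(\eta)$ be the set of $(\xi,z)$ such that, for some $s \in [0,1]$ and some mixed pair $(a,b)$ of $D_i^T\lambda^0$, both $\langle z + s\xi,[a] \rangle$ and $\langle z + s\xi,[b] \rangle$ are at distance at most~$\eta$ from~$\Z$.
These sets are closed, and they decrease to $\mathcal{Z}_i(0)$ as $\eta \to 0$.
By Lemmas~\ref{l:nu} and~\ref{l:arith}, $\nu$-almost every point lies in only finitely many $\mathcal{Z}_i(0)$.
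So we can fix~$i$, and then $\eta > 0$, such that $\nu(\mathcal{Z}_i(\eta)) < \varepsilon'$.

Let $Z_k$ be the union of the $k$-bands~$W$ with $(\xi_k,\theta_Wh_k) \in \mathcal{Z}_i(\eta)$.
For large~$k$ in our subsequence, $\EE\, M_k(Z_k) = \nu_k(\mathcal{Z}_i(\eta)) < \varepsilon'$.
Hence, with probability at least $1 - \varepsilon$, the two bounds by~$\rho$ hold and $M_k(Z_k) \le 2\varepsilon'/\varepsilon$.

Assume that this happens and that $D_i^T\lambda^0$ is not $N$-transverse at level~$k$.
Let $(a,b)$, $s$ and~$s'$ violate the definition.
Put $p = |a|_k$ and $p' = |b|_k \le \Lambda p$.
Extend $f_{k,b}$ periodically, and consider the $p'$-periodic function
$$
F(t) = \frac1N \sum_{n=0}^{N-1} f_{k,b}(s' + t + np).
$$
If $t \in [0,p)$ and $(1_U)_{k,a}(s+t) = 1$, then all terms of this sum equal~$-\rho_V$.
So $\int_0^p |F|^2 \ge \rho^3 p$.
The interval $[0,p)$ is covered by at most $(p+p')/p'$ periods of~$F$.
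Parseval's formula now gives
$$
\frac{\rho^3}{1+\Lambda} \le \frac{1}{p'} \int_0^{p'} |F|^2 = \sum_{\theta \in \Z/p'} \frac{|\hat f_{k,b}(\theta)|^2}{p'^2}\ \bigg| \frac1N \sum_{n=0}^{N-1} e(n\theta p) \bigg|^2,
$$
where $\Z/p'$ denotes the set of integer multiples of~$1/p'$.

Let $\theta \in \Z/p'$ lie in the $k$-band~$W$.
Then $\theta h_k = \theta_W h_k + s''\xi_k$ with $s'' \in [0,1)$.
Moreover $\langle \theta h_k,[b] \rangle = \theta p' \in \Z$ and $\langle \theta h_k,[a] \rangle = \theta p$.
So $\dist(\theta p,\Z) \le \eta$ implies $\theta \in Z_k$.
By Lemma~\ref{l:sieve}~(3), these frequencies contribute at most $CM_k(Z_k)$ to the sum.
For the other frequencies, the last factor is at most $(2N\eta)^{-2}$, and the first factors add up to at most~$1$.
Therefore
$$
\frac{\rho^3}{1+\Lambda} \le \frac{2C\varepsilon'}{\varepsilon} + \frac{1}{(2N\eta)^2}.
$$
The constant~$C$ does not depend on~$i$.
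We may thus choose~$\varepsilon'$ at the outset so that the first term is less than half of the left-hand side.
The inequality then fails for a large~$N$ that does not depend on~$k$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:iet} and~\ref{t:flow}]
We first show that $\PP(\mathcal{B}) = 0$.
Let $\varepsilon > 0$.
Take the configuration and the integer~$N$ from Proposition~\ref{p:trans}, and the corresponding open set~$O$ from Proposition~\ref{p:bal}.
Let $\mathcal{G}_k$ be the event that the configuration is $N$-transverse at level~$k$.
It depends only on $\gamma_1,\ldots,\gamma_k$.
By Proposition~\ref{p:bal} and Theorem~\ref{t:known}~(2),
$$
\PP(\mathcal{B} \mid \gamma_1,\ldots,\gamma_k) \le 1 - \PP(O)/K \quad \mbox{on}\ \mathcal{G}_k.
$$
The sequence $(\gamma_k)$ determines~$\lambda$, so the left-hand side tends to~$1$ almost surely on~$\mathcal{B}$.
Hence $\PP(\mathcal{B} \cap \mathcal{G}_k) \to 0$.
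As $\PP(\mathcal{G}_k) \ge 1 - \varepsilon$ for infinitely many~$k$, we get $\PP(\mathcal{B}) \le \varepsilon$.
So $\PP(\mathcal{B}) = 0$ for all data of type (A) or~(B).

Let $h$ be as in Theorem~\ref{t:flow}.
For $\gamma_1,\ldots,\gamma_j \in \Gamma$, apply case~(A) to the roof~$h_j$, with all letters $\alpha_U, \alpha_V$ and all intervals $J_U, J_V$ with rational endpoints.
These are countably many choices.
By Theorem~\ref{t:known}~(2), for almost every~$\lambda$ and all~$j$, the vector~$\lambda^{(j)}$ avoids all the corresponding sets~$\mathcal{B}$.
The towers over~$I^{(j)}$ partition~$X$, and their widths tend to~$0$.
So, for large~$j$, any given rectangle contains a set of the form $I_\alpha \times J$ of the flow over~$T_{\lambda^{(j)}}$ with roof~$h_j$, where $J$ has rational endpoints.
This proves Theorem~\ref{t:flow}.

For Theorem~\ref{t:iet}, take $h = \one$ and argue in the same way with case~(B).
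For large~$j$, two given non-empty open sets $U_0, V_0 \subset [0,1)$ each contain a floor of a tower over~$I^{(j)}$.
At level~$j$, the product of a floor with $[0,1)$ has the form $I_\alpha \times [m,m+1)$ with $m \in \Z$.
Therefore $\varphi_t(U_0 \times [0,1))$ meets $V_0 \times [0,1)$ for all large~$t$.
For an integer $t = n$, this means that $T_\lambda^n U_0 \cap V_0 \ne \emptyset$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:one}]
In genus one, $T = T_\lambda$ is the first return map of a linear flow on a flat torus to a transverse segment.
If the flow is periodic, then so is~$T$, and there is nothing to prove.
Otherwise, the first return map of~$T$ to a suitable subinterval~$J$ is an irrational rotation~$S$, and the return time~$r$ is a step function.
Let $q_n$ be the denominators of the convergents of the rotation number.
By the Denjoy-Koksma inequality, there are integers $N_n \to \infty$ and~$m$ such that $\big|\sum_{i<q_n} r(S^ix) - N_n\big| \le m$ for all $x \in J$.
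Thus $T^{N_n}x \in \{T^j S^{q_n}x : |j| \le m\}$.

Let $U' \subset J$ be an open interval so short that $\bigcup_{|j| \le m} T^jU'$ misses some open interval~$V$.
Let $U$ be an open interval whose closure lies in~$U'$.
For large~$n$ we have $S^{q_n}U \subset U'$, hence $T^{N_n}U \cap V = \emptyset$.
\end{proof}

\end{document}
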